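# On weak approximation for random trinomial cubic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic surfaces $w^3+\ell(x)w^2+f(x)=0$ over $\mathbb Q$, where $\ell$ is a linear form and $f$ a cubic form in three variables. This family dominates the moduli space of cubic surfaces, and its generic Galois group is $W(E_6)$. We show, unconditionally, that 100% of its members satisfy the Hasse principle and weak approximation, with no place excluded. Thus the conjecture of Colliot-Thélène and Sansuc holds in full for these surfaces.

## 1. Introduction

**1.1. —** Since the examples of Swinnerton-Dyer [SD1], it has been known that the rational points of a smooth cubic surface $S$ need not be dense in $S(\mathbf A_{\mathbb Q})$. Manin [Ma] traced this to the Brauer group. Colliot-Thélène and Sansuc [CS] conjectured that the closure of $S(\mathbb Q)$ is exactly the Brauer–Manin set. Elsenhans and Jahnel [EJ] computed that set when the Brauer group modulo constants has order two or four, and their point counts support the conjecture.

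The conjecture is known when $S$ contains a rational line [CT, SS]. In Picard rank one, the two results closest to ours are the following.

- Swinnerton-Dyer [SD2] showed that a surface with a rational point satisfies weak approximation away from finitely many places, which depend on the surface.
- Browning and Zanoli [BZ], extending work of Browning, Le Boudec and Sawin [BLS], showed that 100% of cubic surfaces over $\mathbb Q$ satisfy the Hasse principle. This had been predicted by Poonen and Voloch [PV].

Neither result gives density in $S(\mathbf A_{\mathbb Q})$. As far as we know, the whole conjecture has not been established for a positive proportion of the soluble members of any family with generic Galois group $W(E_6)$. The purpose of this article is to establish it for almost all members of such a family.

**1.2. —** Let $\ell,f\in\mathbb Z[x_1,x_2,x_3]$ be a linear and a cubic form. We call
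$$S_F\colon\quad F(x,w):=w^3+\ell(x)w^2+f(x)=0$$
a *trinomial* cubic surface. For a form, $|\cdot|$ denotes the largest absolute value of a coefficient.

**Theorem.** *For $|\ell|\le A$, let $E(\ell,A)$ be the number of forms $f$ with $|f|\le A^3$ such that $S_F$ is singular or $S_F(\mathbb Q)$ is not dense in $S_F(\mathbf A_{\mathbb Q})$. Then, for $A\to\infty$,*
$$\max_{|\ell|\le A}E(\ell,A)=o(A^{30}).$$

The total number of forms $f$ is about $2^{10}A^{30}$. No rational point is assumed to exist. The case $\ell=0$ is that of the cyclic cubic surfaces. Over $\overline{\mathbb Q}$, a general cubic surface is trinomial.

**1.3. —** The difficulty lies at the large primes. A counting argument yields points of small height, and these cannot be made to satisfy a condition modulo a huge divisor of the discriminant. We show that, at a large prime, no condition is needed as long as the reduction is only mildly singular and no $p$-adic point reduces to a singularity.

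One then has to know that, for most surfaces, *all* large primes are of this kind. This is a squarefree sieve problem for a polynomial of degree 32. For general cubic forms, we know of a solution only under the $abc$ conjecture [Po].

Our starting point is that, in the trinomial family, the discriminant locus splits into the discriminant loci of two *ternary* cubic forms. For these, the sieve is available by work of Bhargava and Shankar [BS].

**1.4. —** Section 2 treats the discriminant. In Section 3, we attach to a rational point a parametrization that is surjective on $p$-adic points for the large primes just described. The threshold for "large" is independent of both the surface and the point. In Section 4, a variance computation in the manner of [BLS] provides rational points with prescribed behaviour at the remaining places. The theorem is proved in Section 5. We conclude with an application to the moduli space.

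The result falls short of the conjecture itself. It is a statement about almost all surfaces in one family. In particular, it does not settle the case of the surfaces with a Galois invariant double-six studied in [EJ].

## 2. Trinomial cubic surfaces – Generalities

**2.1. Notation. —** Let $V\cong\mathbf A^{13}$ be the space of pairs $F=(\ell,f)$. We put $f^*:=27f+4\ell^3$. Then
$$27F=(3w+2\ell)^2(3w-\ell)+f^*,\qquad \partial_wF=w(3w+2\ell).\tag{1}$$
We write $\Delta$ for the discriminant of a ternary cubic form.

Over a field of characteristic $\ne2,3$, we call $F$ *mild* if each of the plane curves $f=0$ and $f^*=0$ is either smooth or has a node as its only geometric singularity.

**2.2. Lemma. —** *Let the base field be algebraically closed of characteristic $\neq 2,3$.*

i) *$S_F$ is smooth if and only if $\Delta(f)\Delta(f^*)\neq0$.*

ii) *If $F$ is mild, then $S_F$ is smooth or has singularity type $A_1$, $2A_1$, or $A_2$.*

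iii) *If $F$ is mild and the characteristic is zero, then the smooth locus of $S_F$ is simply connected.*

**Proof.** i) By (1), the singular points of $S_F$ are the points $(x:0)$ for $x$ singular on $f=0$ and the points $(x:-2\ell(x)/3)$ for $x$ singular on $f^*=0$.

ii) A node $x$ with $\ell(x)\ne0$ yields a singularity of type $A_1$. If $\ell(x)=0$, then $f^*$ and $27f$ have the same 2-jet at $x$. Hence $x$ is the node of both curves, and $(x:0)$ is the only singular point of $S_F$. There, the quadratic part of $F$ has rank two, its kernel is the $w$-axis, and $F$ restricts to $w^3$ on that axis. The type is therefore $A_2$.

iii) We may work over $\mathbb C$. The minimal resolution is a rational surface and thus simply connected. The fundamental group in question is therefore normally generated by small loops around the $(-2)$-curves. Such a loop is trivial if some smooth rational curve meets the given $(-2)$-curve transversally in one point and meets no other $(-2)$-curve.

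Projection from a singular point identifies the resolution with $\mathbf P^2$ blown up in six points, possibly infinitely near, on the conic given by the tangent cone [BW]. For the types $A_1$ and $2A_1$, the conic is smooth and at least four of the six points are simple. For the type $A_2$, the conic consists of two lines, each carrying three simple points. The exceptional curves over the simple points are as required. In the case $2A_1$, we apply this to each of the two nodes. ∎

**2.3. Definition. —** A prime $p>3$ is *harmless* for $F\in V(\mathbb Z_p)$ if $p^2$ divides neither $\Delta(f)$ nor $\Delta(f^*)$.

**2.4. Lemma. —** *If $p$ is harmless for $F$, then $F\bmod p$ is mild and every point of $S_F(\mathbb Q_p)$ reduces to a smooth point.*

**Proof.** We use the following fact [PS]. If the discriminant of a hypersurface over $\mathbb Z_p$ has valuation one, then the hypersurface is a regular scheme and its special fibre has a single singular point, which is a non-degenerate double point.

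This shows that $F\bmod p$ is mild. Let $(x,w)\in\mathbb Z_p^4$ be a primitive zero of $F$ with singular reduction. If $p\mid w$, then $x$ reduces to the node of $f=0$, and $f(x)\equiv0\pmod{p^2}$. This contradicts regularity. If $p\mid 3w+2\ell(x)$, then (1) gives the same contradiction for $f^*$. ∎

**2.5. —** The height of a ternary cubic form is $\max(|I|^3,J^2/4)$, for $I$ and $J$ its invariants of degrees four and six. The form is called *strongly irreducible* if it is irreducible and has no rational flex. We need the uniformity estimate of [BS, Section 2] in the following qualitative form.

**Theorem** (Bhargava–Shankar). *Let $N(M,Y)$ be the number of $\mathrm{SL}_3(\mathbb Z)$-classes of strongly irreducible integral ternary cubic forms of height $<Y$ whose discriminant is non-zero and divisible by the square of a prime $>M$. Then*
$$\lim_{M\to\infty}\ \limsup_{Y\to\infty}\ N(M,Y)/Y^{5/6}=0 .$$

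**2.6. Proposition. —** *For every $\varepsilon>0$, there is an $M$ with the following property. For all large $A$ and all $|\ell|\le A$, there are at most $\varepsilon A^{30}$ forms $f$ with $|f|\le A^3$ for which some prime $p>M$ is not harmless.*

**Proof.** For fixed $\ell$, the map $f\mapsto f^*$ is injective, and $|f^*|\le T:=51A^3$. It is therefore enough to show that an arbitrarily small proportion of the forms $h$ with $|h|\le T$ have $p^2\mid\Delta(h)$ for some $p>M$.

Let $K$ be the set of real forms with $|h|\le1$ and $|\Delta(h)|\ge\eta$. For small $\eta>0$, the integral forms outside $TK$ make up a small proportion. The forms that are not strongly irreducible form a thin set and so have density zero.

Smooth cubics are stable, so $\mathrm{SL}_3(\mathbb R)$ acts properly on $\{\Delta\ne0\}$. Hence only finitely many $\gamma\in\mathrm{SL}_3(\mathbb Z)$ satisfy $\gamma K\cap K\neq\emptyset$. Consequently, each $\mathrm{SL}_3(\mathbb Z)$-class meets $TK$ in $O_\eta(1)$ forms.

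The forms in $TK$ have height $O(T^{12})$. The assertion follows from 2.5, by choosing first $\eta$ and then $M$. ∎

## 3. One rational point

**3.1. —** The idea of deriving approximation at infinitely many primes from a single rational point is due to Swinnerton-Dyer [SD2]. We need a version that is uniform in the surface and in the point. It is built on the unirationality construction of Kollár [Ko].

If a line meets $S=S_F$ in exactly three distinct points $a,b,c$, we write $c=a\circ b$. The three points are then smooth. The scheme of such triples projects by an open immersion to any two of its factors. For a smooth point $a$ on a mild surface, $y\mapsto a\circ y$ is a birational involution.

**3.2. Definition. —** Let $P$ be a smooth point of $S$, and let $t=(u,a,b)\in(\mathbf A^4)^3$ represent three points of $\mathbf P^3$.

The line $Pu$ meets $S$ in two further points $z,z'$. The line $ab$ meets the tangent plane $T_zS$ in a point $d$. The line $zd$ is tangent to $S$ at $z$, and we let $c$ be its residual point of intersection with $S$. In the same way, $z'$ yields a point $c'$. We put
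$$\varphi_P(t):=c\circ c',\qquad \psi_P(t,t'):=\varphi_P(t)\circ\varphi_P(t'),$$
and, for $s,s'\in\mathbf A^{24}$,
$$\Omega_P(s,s'):=\big(P\circ\psi_P(s)\big)\circ\psi_P(s') .$$

The domain of $\varphi_P$ is the open set on which $P,z,z'$ are distinct, each step is defined, and the resulting map is smooth. The domains of $\psi_P$ and $\Omega_P$ are the open sets on which the compositions displayed are defined.

**3.3. Remark. —** The construction is symmetric in $z$ and $z'$, so the maps are defined over the field of definition of $(F,P)$. They are the fibres of morphisms over the scheme of all pairs $(F,P)$, which is of finite type over $\mathbb Z[1/6]$. By 3.1, these morphisms are smooth.

The construction also commutes with linear changes of coordinates, provided these are applied to the parameters as well.

**3.4. Lemma. —** *Let the base field $\kappa$ be algebraically closed of characteristic zero. Let $F$ be mild and let $P$ be any smooth point of $S$.*

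i) *The domain of $\varphi_P$ is not empty.*

ii) *The fibre of $\psi_P$ over a general point of $S$ is non-empty and irreducible.*

**Proof.** i) We have to show that the construction is generically defined and dominant. There are only finitely many lines on $S$. For general $u$, the points $z$ and $z'$ lie on none of them. The tangent sections $C=S\cap T_zS$ and $C'=S\cap T_{z'}S$ are then irreducible cubics, singular only at $z$ and $z'$, respectively. In particular, they lie in distinct planes.

For general $a,b$, the pair $(c,c')$ is general in $C\times C'$. We have $T_cS\neq T_{z'}S$, since $c$ is not singular on $C'$. Thus $c'\notin T_cS$, and likewise $c\notin T_{c'}S$. Hence $c\circ c'$ is defined. In coordinates, it equals $\lambda c+\mu c'$ with $\lambda\mu\ne0$.

In characteristic zero, the tangent lines of $C$ do not all pass through one point. The tangent lines to $C$ at $c$ and to $C'$ at $c'$ therefore meet the line $T_zS\cap T_{z'}S$ in different points, which means that they are skew. Modulo $\langle c,c'\rangle$, the differential of $c\circ c'$ is $\lambda\,dc+\mu\,dc'$. This has rank two.

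ii) *First step. Reduction to field extensions.* Let $E$ be the algebraic closure of $\kappa(S)$ in the function field of the source of $\varphi_P$. Let $\widetilde E$ be its Galois closure. For a smooth point $Q\in S$, let $\gamma$ be the involution $y\mapsto Q\circ y$.

The fibre of $\psi_P$ over $Q$ consists of the pairs $(t,t')$ with $\varphi_P(t')=\gamma(\varphi_P(t))$. It is non-empty, and it is smooth over $S$ via $\varphi_P(t)$. So each of its components dominates $S$. It is therefore irreducible as soon as $E$ and $\gamma^*E$ are linearly disjoint over $\kappa(S)$. For this, it suffices that $\widetilde E\cap\gamma^*\widetilde E=\kappa(S)$.

*Second step. Ramification.* Let $D\subset S$ be the union of the curves along which $\widetilde E$ ramifies. On each component of $D$, fix a point $e$ that is smooth on $S$. The map $Q\mapsto Q\circ e$ is birational. Hence, for general $Q$, all the points $Q\circ e$ are defined and lie outside $D$.

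For such $Q$, the extension $\gamma^*\widetilde E$ is unramified along every component of $D$, while $\widetilde E$ is unramified along every other curve. Their intersection is thus unramified in codimension one. By purity of the branch locus and Lemma 2.2.iii), it is trivial. ∎

**3.5. Proposition. —** *There is an absolute constant $p_0$ with the following property. If $p>p_0$ is harmless for $F\in V(\mathbb Z_p)$, then, for every $P\in S_F(\mathbb Q_p)$, the map $\Omega_P$ is surjective on $\mathbb Q_p$-points.*

**Proof.** *First step. Spreading out.* Consider the triples $(F,P,Q)$, over arbitrary fields of characteristic $\ne2,3$, such that $F$ is mild and $P,Q$ are smooth points of $S_F$. They form a constructible subset of a scheme of finite type over $\mathbb Z[1/6]$.

Call $y\in S_F$ *admissible* if $\psi_P^{-1}(y)$ is non-empty and geometrically irreducible. Let $Y\subset S_F$ be the set of admissible points $y$ for which
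$$y':=Q\circ(P\circ y)$$
is defined and admissible. By [EGA, 9.7.7], the sets $Y$ are the fibres of a constructible set. The condition that $Y$ be dense in $S_F$ is then constructible in $(F,P,Q)$, too [EGA, 9.5.3].

By Lemma 3.4, this condition holds for every triple in characteristic zero. The image in $\operatorname{Spec}\mathbb Z$ of the locus where it fails is constructible and misses the generic point. So $Y$ is dense for all triples of sufficiently large characteristic.

*Second step. Finite fields.* A mild surface is geometrically irreducible, and the Lang–Weil estimates are uniform in constructible families. Thus there is a $p_0$ such that the following holds for $p>p_0$ and every triple over $\mathbb F_p$. The set $Y$ contains an $\mathbb F_p$-point $y$, and there are $\mathbb F_p$-points $\bar s,\bar s'$ with $\psi_P(\bar s)=y$ and $\psi_P(\bar s')=y'$.

*Third step. Lifting.* Now let $P,Q\in S_F(\mathbb Q_p)=S_F(\mathbb Z_p)$. By Lemma 2.4, the second step applies to their reductions. Lift $\bar s$ to some $s\in\mathbb Z_p^{24}$. Then $Q\circ(P\circ\psi_P(s))$ is a $\mathbb Z_p$-point reducing to $y'$.

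As $\psi_P$ is smooth, Hensel's lemma lifts $\bar s'$ to an $s'$ such that $\psi_P(s')$ is this point. That means $\Omega_P(s,s')=Q$. ∎

**3.6. Proposition. —** *Let $v$ be any place, and fix a metric inducing the topology of $\mathbf P^3(\mathbb Q_v)$. Let $K\subset V(\mathbb Q_v)$ be a compact set of forms defining smooth surfaces. Then there is an $r>0$ with the following property. For $F\in K$ and points $P,Q\in S_F(\mathbb Q_v)$ at distance $<r$, the point $Q$ is the image under $\Omega_P$ of a $\mathbb Q_v$-point.*

**Proof.** The morphism $(F,P,s,s')\mapsto(F,P,\Omega_P(s,s'))$ is smooth, so its image on $\mathbb Q_v$-points is open. By Lemma 3.4, $P\circ\psi_P(s)$ is defined for general $s\in\mathbb Q_v^{24}$, and then $\Omega_P(s,s)=P$. The image thus contains all triples $(F,P,P)$ with $F\in K$. The assertion follows by compactness. ∎

## 4. Rational points with prescribed local behaviour

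**4.1. Notation. —** At the real place, we rescale. For $F=(\ell,f)$ and $P=(x:w)$, put
$$F_\infty:=(\ell/A,\ f/A^3),\qquad P_\infty:=(x:w/A).$$
Then $P\in S_F$ if and only if $P_\infty\in S_{F_\infty}$. For a prime $p$, we put $F_p:=F$ and $P_p:=P$.

**4.2. Fact. —** *Let $\Phi$ be a smooth function with compact support on $\mathbb R^{10}$. Let $\Lambda\subset\mathbb R^{10}$ be a lattice of any rank whose real span is spanned by lattice vectors of length $\le\eta\le1$. Then, uniformly in $a\in\mathbb R^{10}$,*
$$\operatorname{covol}(\Lambda)\sum_{h\in a+\Lambda}\Phi(h)=\int_{a+\mathbb R\Lambda}\Phi+O_\Phi(\eta).$$

Indeed, $\Lambda$ has a fundamental domain of diameter $O(\eta)$.

**4.3. Proposition. —** *Let $\Sigma$ be a finite set of places containing $\infty$. For $v\in\Sigma$, let $O_v\subset\mathbf P^3(\mathbb Q_v)$ be open. Let $K_v$ be a compact subset of $V(\mathbb Z_v)$, or of $V(\mathbb R)$ for $v=\infty$. Suppose that every element of $K_v$ defines a smooth surface with a point in $O_v$.*

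*Then, uniformly for $|\ell|\le A$, there are only $o(A^{30})$ forms $f$ with $|f|\le A^3$ such that*

- *$S_F(\mathbf A_{\mathbb Q})\ne\emptyset$ and $F_v\in K_v$ for all $v\in\Sigma$, but*
- *there is no $P\in S_F(\mathbb Q)$ with $P_v\in O_v$ for all $v\in\Sigma$.*

**Proof.** Fix $0<\varepsilon<1$. We show that the number in question is $O(\varepsilon A^{30})$ for large $A$.

Throughout, the constants in $O(\varepsilon)$ are absolute. Unless stated otherwise, the other implied constants and the $o$-terms may depend on the choices made in the first two steps. They never depend on $\ell$ or on the points $x,x'$ below.

*First step. The small primes.* Choose $M\geq\varepsilon^{-4}$ larger than all primes in $\Sigma$. For a prime $p\le M$ outside $\Sigma$, put $O_p:=\mathbf P^3(\mathbb Q_p)$ and
$$K_p:=\{F\in V(\mathbb Z_p)\mid S_F(\mathbb Q_p)\ne\emptyset,\ p^k\nmid\Delta(f)\Delta(f^*)\}.$$
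This set is compact. For $k$ large, the conditions on the discriminant exclude only $O(\varepsilon A^{30})$ forms, uniformly in $\ell$. So we may assume that $\Sigma$ consists of $\infty$ and all primes $\le M$.

On a smooth $S_F$, the points with $\partial_wF\ne0$ are dense in $S_F(\mathbb Q_v)$. By Hensel's lemma and compactness, there is an $e$ with the following property. For $p\le M$, every $F\in K_p$ has a primitive zero with $v_p(\partial_wF)\le e$ whose whole residue class modulo $p^{e+1}$ lies in $O_p$.

Put $W:=\prod_{p\le M}p^{2e+1}$. Fix a residue class modulo $W$ that meets $\prod_pK_p$, represented by $F_0=(\ell,f_0)$. The Chinese remainder theorem yields $(x_0,w_0)\in\mathbb Z^4$ such that, for
$$\delta:=\gcd(\partial_wF_0(x_0,w_0),W)\quad\text{and}\quad W':=W/\delta,$$
the following hold.

- $W$ divides $F_0(x_0,w_0)$.
- $p\delta^2$ divides $W$ for all $p\le M$.
- Every integral vector congruent to $(x_0,w_0)$ modulo $W'$ defines a point of $O_p$ for all $p\le M$.

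Since $F_0$ is monic in $w$, the vector $x_0$ is non-zero modulo every $p\le M$.

For $x\equiv x_0\pmod W$, Taylor expansion shows that
$$u_x(j):=F_0(x,w_0+W'j)/W$$
is an integral polynomial in $j$ that has degree exactly one modulo each $p\le M$. Hence $u_x$ permutes the residues modulo every power of such a prime.

*Second step. The real place.* Every element of $K_\infty$ has a neighbourhood for which there are a closed ball $\mathscr D\subset\mathbb R^3\setminus\{0\}$, a compact interval $I$, and a number $J>0$ with the following properties. The set $\mathscr D\times I$ maps into $O_\infty$. For $G$ in the neighbourhood and $\xi\in\mathscr D$, the polynomial $G(\xi,\cdot)$ has exactly one zero in $I$. Finally, for such $G$,
$$J\le|\partial_wG|^{-1}\le(1+\varepsilon)J\quad\text{on }\mathscr D\times I.\tag{2}$$

Choose finitely many smooth functions $\Phi\ge0$ on $V(\mathbb R)$, each with compact support in such a neighbourhood and in $[-2,2]^{13}$. We arrange that their sum is at most $1$ everywhere and equal to $1$ on $K_\infty\cap[-1,1]^{13}$.

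Fix one of them. For a function $H$ of $f$, write
$$\langle H\rangle:=\sum_{f\equiv f_0\ (\mathrm{mod}\ W)}\Phi(F_\infty)H(f).$$
We will construct a function $N$ that counts rational points of the desired kind and satisfies
$$\langle\mathbf 1_{N=0}\rangle\le O(\varepsilon)\langle1\rangle+o(A^{30}).\tag{3}$$
Summing (3) over the finitely many functions $\Phi$ and residue classes then proves the proposition.

*Third step. The counting function.* Put $B:=A^{5/2}$. Let $\mathscr X$ be the set of primitive $x\in B\mathscr D\cap\mathbb Z^3$ with $x\equiv x_0\pmod W$ that are annihilated by two independent integral linear forms of length $\le B^{11/20}$.

The last condition is almost always satisfied. If it fails, then, by Minkowski's second theorem, $x$ is annihilated by a primitive form $a$ of length $\ll B^{9/20}$. Each such $a$ annihilates $\ll B^2/|a|$ vectors of length $\ll B$. Altogether, this excludes $O(B^{29/10})$ vectors.

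Thus $n:=\#\mathscr X\asymp B^3$. Moreover, for fixed $d$ prime to $W$, the set $\mathscr X$ is asymptotically equidistributed in $\mathbf P^2(\mathbb Z/d\mathbb Z)$.

For $x\in\mathscr X$, let $N_x(f)$ be the number of integers $w=w_0+W'j\in AB\cdot I$ with $F(x,w)=0$. Write $x=B\xi$ and $w=AB\tau$. Then
$$F(x,w)=A^3B^3F_\infty(\xi,\tau).$$
So $N_x\in\{0,1\}$ whenever $\Phi(F_\infty)\ne0$. Put
$$N:=\sum_{x\in\mathscr X}N_x,\qquad \sigma:=\frac{\delta J}{A^2B^2}.$$
Note that $n\sigma\asymp A^{1/2}$.

*Fourth step. The first moment.* For $f=f_0+Wh$, the equation $F(x,w)=0$ reads $h(x)=-u_x(j)$.

Let $\nu(x)\in\mathbb Z^{10}$ be the vector of the cubic monomials in $x$. The map $h\mapsto h(x)$ is onto $\mathbb Z$, and its kernel has covolume $\|\nu(x)\|$. Over $\mathbb Q$, the kernel is spanned by the products of the two short linear forms with quadratic monomials. These have length $\ll B^{11/20}=o(A^3)$.

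Let $\mu_\xi$ be the density of the push-forward of the measure $\Phi(\ell/A,\mathsf f)\,d\mathsf f$ under $\mathsf f\mapsto\mathsf f(\xi)$. Put
$$m_\xi(\tau):=-\tau^3-\ell(\xi)\tau^2/A .$$
By Fact 4.2, a given $w$ contributes
$$(A^3/W)^9B^{-3}\big(\mu_\xi(m_\xi(\tau))+o(1)\big)$$
to $\langle N_x\rangle$.

The sum over $w$ is a Riemann sum of mesh $W'/(AB)$. A change of variables and (2) show that
$$\int_I\mu_\xi(m_\xi(\tau))\,d\tau=(1+O(\varepsilon))\,J\int\Phi(\ell/A,\mathsf f)\,d\mathsf f .$$
On the other hand, $\langle1\rangle=(A^3/W)^{10}\big(\int\Phi(\ell/A,\mathsf f)\,d\mathsf f+o(1)\big)$. We obtain
$$\langle N\rangle=n\sigma\big((1+O(\varepsilon))\langle1\rangle+o(A^{30})\big).\tag{4}$$

*Fifth step. Pairs of points.* Let $x\ne x'$ be in $\mathscr X$. They are linearly independent, since they are primitive and $\mathscr D$ lies in an open half-space. Let $g$ be the greatest common divisor of the coordinates of $x\wedge x'$, and put $\theta:=\|x\wedge x'\|/B^2$.

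In a suitable basis of $\mathbb Z^3$, we have $x=(1,0,0)$ and $x'=(\lambda,g,0)$ with $\gcd(\lambda,g)=1$. One reads off that the image of $h\mapsto(h(x),h(x'))$ is
$$\{(m,m')\in\mathbb Z^2\mid m'\equiv\lambda^3m\pmod g\}.$$
The kernel therefore has covolume $\|\nu(x)\wedge\nu(x')\|/g\asymp B^6\theta/g$. Here we use that the Veronese embedding of $\mathbf P^2(\mathbb R)$ is bi-Lipschitz.

Over $\mathbb Q$, the kernel is spanned by the products $aa'x_i$, for linear forms $a,a'$ with $a(x)=a'(x')=0$. This is seen by taking $x$ and $x'$ as coordinate points. By the definition of $\mathscr X$, the kernel is thus spanned by lattice vectors of length $\ll B^{11/10}=A^{11/4}$. So Fact 4.2 applies to *every* pair.

Let $\mu_{\xi,\xi'}\ll\theta^{-1}$ be the density of the push-forward of $\Phi(\ell/A,\mathsf f)\,d\mathsf f$ under $\mathsf f\mapsto(\mathsf f(\xi),\mathsf f(\xi'))$. A pair $(w,w')$ contributes to $\langle N_xN_{x'}\rangle$ only if
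$$u_{x'}(j')\equiv\lambda^3u_x(j)\pmod g .\tag{5}$$
In that case, it contributes
$$(A^3/W)^8\,g\,B^{-6}\Big(\mu_{\xi,\xi'}\big(m_\xi(\tau),m_{\xi'}(\tau')\big)+o(\theta^{-1})\Big).\tag{6}$$

Let $d$ be the largest divisor of $g$ prime to $W$, and fix $j$. By the first step, (5) has exactly one solution $j'$ modulo $g/d$. Modulo $d$, it says that $w'$ is a root of a monic cubic polynomial.

An integral root of such a polynomial modulo $p^k$ lies within $p^{-k/3}$ of one of its three roots in $\overline{\mathbb Q}_p$. Hence the solutions $j'$ modulo $d$ lie in at most $3^{\omega(d)}$ classes modulo a divisor of $d$ that is at least $d^{1/3}$. This has two consequences.

First, since $g\ll B^2$, the number of $w'\in AB\cdot I$ satisfying (5) is
$$\ll3^{\omega(g)}(ABg^{-1/3}+1)\ll ABg^{-1/4}.$$
Together with (6), this gives, for all pairs,
$$\langle N_xN_{x'}\rangle\ll\sigma^2A^{30}\,g^{3/4}\theta^{-1}.\tag{7}$$

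Second, write the proportion of solutions of (5) in $(\mathbb Z/g\mathbb Z)^2$ as $\rho/g$. Then $\rho=1$ for $d=1$. In general, $\rho\ll d^{3/4}$ with an absolute constant.

Fix $R\geq 1$. For $g\le R$ and $\theta\ge1/R$, the sum of (6) over each class of solutions is a Riemann sum for a function with uniformly bounded derivatives. As in the fourth step, we find
$$\langle N_xN_{x'}\rangle=\sigma^2\big(\rho\,(1+O(\varepsilon))\langle1\rangle+o_R(A^{30})\big).\tag{8}$$

*Sixth step. The second moment.* Write $x\wedge x'=gb$ with $b$ primitive, so that $|b|\ll B^2/g$. Given $b$, the primitive vector $x$ lies in a plane lattice of covolume $\asymp|b|$. This leaves $\ll 1+B^2/|b|\ll B^2/|b|$ possibilities for $x$.

Given $g$, $b$ and $x$, the vector $x'$ is determined modulo $\mathbb Zx$, which leaves $O(1)$ possibilities. Therefore, for each $g$ and each $\theta_0>0$,
$$\sum_{\substack{x,x'\text{ with this }g\\ \theta\le\theta_0}}\frac{g^{3/4}}{\theta}\ \ll\sum_{0<|b|\ll\theta_0B^2/g}g^{3/4}\,\frac{B^2}{g|b|}\cdot\frac{B^2}{|b|}\ \ll\ \theta_0B^6g^{-5/4}.$$
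We always have $\theta\ll1$. By (7), the pairs with $g>R$ or $\theta<1/R$ thus contribute $\ll R^{-1/4}(n\sigma)^2A^{30}$ to $\langle N^2\rangle$.

To the other pairs we apply (8). Those with a given value of $d$ have the same image in $\mathbf P^2(\mathbb Z/d\mathbb Z)$, so there are at most $(d^{-2}+o_R(1))n^2$ of them. If $d>1$, then $d>M$, and
$$\sum_{d>M}d^{3/4-2}=O(M^{-1/4})=O(\varepsilon).$$
Finally, the diagonal contributes $\langle N\rangle=o((n\sigma)^2A^{30})$.

Letting first $A$ and then $R$ tend to infinity, we find
$$\langle N^2\rangle\le(n\sigma)^2\big((1+O(\varepsilon))\langle1\rangle+o(A^{30})\big).$$
With (4), this yields
$$\big\langle(N/(n\sigma)-1)^2\big\rangle\le O(\varepsilon)\langle1\rangle+o(A^{30}),$$
which implies (3). ∎

## 5. All places at once

**5.1. Proof of Theorem 1.2. —** Let $\varepsilon>0$.

*First step. The exceptional forms.* Choose $M\ge\max(p_0,3)$ as in Proposition 2.6. Let $\Sigma$ consist of $\infty$ and the primes $\le M$.

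For $v\in\Sigma$, let $K_v$ be the set of all $F\in V(\mathbb Q_v)$ whose coefficients have absolute value $\le1$ and which satisfy $|\Delta(f)\Delta(f^*)|_v\ge\eta$. These sets are compact. By Lemma 2.2.i), they consist of smooth surfaces.

Choose $\eta>0$ so small that, for large $A$, at most $\varepsilon A^{30}$ forms $f$ have $F_v\notin K_v$ for some $v\in\Sigma$. This choice can be made uniformly in $\ell$, because $f^*$ is a translate of $27f$.

Let $r_v$ be the radius that Proposition 3.6 attaches to $K_v$. Cover $\mathbf P^3(\mathbb Q_v)$ by finitely many closed balls $B_{v,i}$ of radius $r_v/3$. Let $O_{v,i}$ be the concentric open ball of radius $r_v/2$. The set
$$K_{v,i}:=\{F\in K_v\mid S_F(\mathbb Q_v)\cap B_{v,i}\neq\emptyset\}$$
is compact.

We apply Proposition 4.3 to $(K_{v,i_v},O_{v,i_v})_{v\in\Sigma}$, for each of the finitely many choices of indices $(i_v)$. Altogether, we have now excluded at most $2\varepsilon A^{30}+o(A^{30})$ forms $f$.

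*Second step. Approximation.* Let $F$ be one of the remaining forms. Then $S_F$ is smooth. If it has no adelic point, there is nothing more to show. Otherwise, let $(Q^{(v)})_v$ be any adelic point.

By the first step, there is a point $P\in S_F(\mathbb Q)$ at distance less than $r_v$ from $Q^{(v)}$ for every $v\in\Sigma$. At the real place, the distance is measured after the rescaling of 4.1.

We claim that, for every place $v$,
$$Q^{(v)}=\Omega_P(s_v)\quad\text{for some }s_v\in\mathbb Q_v^{48}.$$
For $v\in\Sigma$, this is Proposition 3.6. The rescaling does not matter, by Remark 3.3. Every other place is a harmless prime larger than $p_0$, and there the claim is Proposition 3.5.

The map $\Omega_P$ is defined over $\mathbb Q$ on an open subset of $\mathbf A^{48}$. Given any finite set of places, choose $s\in\mathbb Q^{48}$ close to $s_v$ at each of them. Then $\Omega_P(s)\in S_F(\mathbb Q)$ is close to $Q^{(v)}$ at each of them. Hence $S_F(\mathbb Q)$ is dense in $S_F(\mathbf A_{\mathbb Q})$.

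As $\varepsilon$ was arbitrary, the theorem follows. ∎

## 6. Application: Surfaces with Galois group $W(E_6)$

**6.1. Lemma. —** *The trinomial family dominates the moduli space of cubic surfaces. Its geometric monodromy group on the 27 lines is $W(E_6)$.*

**Proof.** We work over $\mathbb C$. By Sylvester's pentahedral theorem, a general cubic form can be written as
$$a_1x_1^3+a_2x_2^3+a_3x_3^3+q(w,\ x_1+x_2+x_3),$$
for a binary cubic form $q$ that is monic in $w$. Let $c$ be a critical point of $q(\cdot,1)$. The substitution $w\mapsto w+c(x_1+x_2+x_3)$ removes the term linear in $w$. This proves the first assertion.

For general $F\in V(\mathbb C)$, consider the pencil $F-tx_3^3$, which lies in $V$. Its base curve $C$ is smooth. By (1), the polynomial $F(x_1,x_2,1,w)$ has eight non-degenerate critical points with distinct critical values, four coming from $f$ and four from $f^*$.

The leading form of this polynomial is smooth, so the eight vanishing cycles generate $H_2(S_F\setminus C,\mathbb Z)$ [Br]. That group maps onto $C^\perp\subset H_2(S_F,\mathbb Z)$, which is the lattice $E_6$. The monodromy group thus contains the reflections in a set of roots generating this lattice. These reflections generate $W(E_6)$. ∎

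**6.2. Corollary. —** *Order the trinomial cubic surfaces by $\max(|\ell|,|f|^{1/3})$. A set of lower density greater than $0.97$ among them has all of the following properties.*

i) *The Galois group operating on the 27 lines is $W(E_6)$. In particular, the Picard rank is one.*

ii) *$S(\mathbb Q)$ is non-empty and dense in $S(\mathbf A_{\mathbb Q})$.*

*These surfaces are Zariski dense in the moduli space of cubic surfaces.*

**Proof.** By Lemma 6.1 and Hilbert's irreducibility theorem, i) holds for 100% of the surfaces.

The surface $S_F$ contains the plane cubic $w=f=0$. By [BCF], the proportion of ternary cubic forms that are everywhere locally soluble is approximately $0.9726$. Theorem 1.2 now gives ii) on a set of at least that lower density.

A set of positive lower density is Zariski dense in $V$, and $V$ dominates the moduli space. ∎
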